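# No percolation at the self-dual point of the random-cluster model with q < 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** For cluster weight $0<q<1$ the random-cluster model has no FKG inequality. We prove that on $\mathbb Z^d$ it has exactly one translation-invariant infinite-volume measure for every $p\in(0,1)$. Uniqueness holds even among measures that are periodic in only $d-1$ coordinate directions. On $\mathbb Z^2$, at the self-dual point, this measure has no infinite primal or dual cluster, its two-point function decays at least polynomially, and its mean cluster size is infinite. This is the analogue of the Harris–Zhang theorem for $q<1$, where previously only half-plane non-coexistence was known.

## 1. Introduction

### 1.1 The model

Fix $d\ge2$ and $p,q\in(0,1)$. Put $v=p/(1-p)$ and $b=\log(1/q)$. For a finite set $F$ of edges of $\mathbb Z^d$, let $V(F)$ be its set of endpoints, and let $\partial F\subset V(F)$ consist of the vertices incident to an edge outside $F$. A boundary condition is a partition $\xi$ of $\partial F$. The random-cluster measure is
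$$\phi_F^\xi(\omega)\propto v^{|\omega|}q^{k^\xi(\omega)},\qquad \omega\subset F,$$
where $k^\xi(\omega)$ counts the components of $(V(F),\omega)$ after each block of $\xi$ is identified to a point. We write $\phi_F^0$ for the free measure, in which all blocks are singletons.

Let $\mathcal G=\mathcal G_{p,q}$ be the set of probability measures on edge configurations of $\mathbb Z^d$ whose marginal on every finite $F$ is a convex combination of the measures $\phi_F^\xi$. By the domain Markov property, $\mathcal G$ contains all infinite-volume limits with arbitrary or periodic boundary conditions. It also contains all DLR measures. It is nonempty, convex, weakly compact, and stable under lattice symmetries. Its elements have finite energy: given the other edges, an edge is open with probability between $p$ and $v/(v+q)$.

### 1.2 Previous results

Let $p_{\rm sd}=\sqrt q/(1+\sqrt q)$ be the self-dual point on $\mathbb Z^2$. For $q=1$, Harris [13] proved that there is no percolation at $p_{\rm sd}$. Zhang's argument extends this to the free measure for $q\ge1$; see [12]. For $q\ge 1$ the self-dual point is critical [2], and the transition is continuous for $1\le q\le4$ [10]. These proofs all use positive association.

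For $q<1$, the best results I know of are the following.

- Beffara, Faipeur and Oke [3], improving [12, Theorem 5.119], prove uniqueness and decide whether percolation occurs in the ranges reached by comparison with Bernoulli percolation. On $\mathbb Z^2$ these are $p<q/(1+q)+\delta$ and $p>1/2-\delta$, for a small $\delta=\delta(q)>0$. They do not contain $p_{\rm sd}$.
- Klausen and Kravitz [14] prove that, for subsequential limits of torus measures, infinite primal and dual clusters cannot coexist *in a half-plane*. Timár [17] reproved and generalised their non-coexistence theorem by mass transport.

Klausen and Kravitz note that for $q<1$ "not even the analogue of Zhang's result is known". They also note that convergence of the finite-volume measures is not known for any choice of boundary conditions [14, §3].

### 1.3 New results

A function $g$ is *local* if it depends on finitely many edges. Write $g_z$ for its translate by $z$, and let $Z_L=\{0,\dots,L-1\}^{d-1}\times\{0\}$.

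**Theorem 1.** Let $d\ge2$ and $p,q\in(0,1)$. There is a translation-invariant $\phi=\phi_{p,q}\in\mathcal G$ such that, for every local $g$,
$$\lim_{L\to\infty}\ \sup_{\mu\in\mathcal G}\ \frac1{|Z_L|}\sum_{z\in Z_L}|\mu(g_z)-\phi(g)|=0.\tag{1}$$
Consequently, $\phi$ is the only element of $\mathcal G$ invariant under a finite-index subgroup of $\mathbb Z^{d-1}\times\{0\}$. It is invariant under all lattice symmetries, is weakly continuous in $p$, and is the limit of the torus measures.

**Theorem 2.** Let $d=2$, $q\in(0,1)$ and $\phi=\phi_{p_{\rm sd},q}$.

1. There is $\gamma=\gamma(q)>0$ such that $\phi(x\leftrightarrow y)\le 2(1+\|x-y\|_1)^{-\gamma}$ for all $x,y$.
2. Almost surely there is no infinite primal cluster and no infinite dual cluster.
3. For all $n\ge1$, $\phi(0\leftrightarrow\partial[-n,n]^2)\ge 1/(2n)$. In particular, the mean cluster size is infinite.
4. As $p\to p_{\rm sd}$, we have $\phi_{p,q}(0\leftrightarrow\infty)\to0$, and the mean cluster size under $\phi_{p,q}$ tends to infinity.

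Two stronger statements are not proved here. First, I do not show that percolation occurs exactly when $p>p_{\rm sd}$; monotonicity in $p$ is not available for $q<1$. Second, measures with no invariance at all are controlled only in the averaged sense (1).

### 1.4 Method and credit

One ingredient of Theorem 1 is Timár's substitute for FKG [17]. Mass transport forbids an infinite cluster with finitely many lowest points, and finite energy turns this into a restriction on half-space clusters. Here we use his argument for a different purpose. It shows that the boundary condition induced on a hyperplane is determined by a thick slab, up to a small density of errors.

We combine this with Gaussian concentration, which holds because $q<1$ [4, 7]. The principle that Gaussian concentration forces uniqueness of fully translation-invariant states is known for lattice spin systems [6]. The half-space argument is what gives the stronger, surface-order statement (1).

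Theorem 2 also uses the Baxter–Kelland–Wu correspondence with the six-vertex model [1]. The resulting identities for characteristic functions appear in work of Dubédat [8] and Lis [15]. Glazman and Lammers [11] used them to deduce continuity of the transition from delocalisation when $1\le q\le4$. We take the six-vertex model with free boundary, for which every term of the identity is nonnegative. The associated loop measure is not a random-cluster measure, but concentration identifies its bulk limit.

## 2. Quoted results

**(A) Brändén–Huh** [4, Theorems 2.10, 2.30 and 4.10, Corollary 2.32, Proposition 3.1]. For a matroid on an $n$-element set $E$ and $0<q\le1$, the polynomial
$$\sum_{A\subset E}q^{-\operatorname{rk}A}\,w_0^{\,n-|A|}\prod_{e\in A}w_e$$
is Lorentzian. Lorentzian polynomials are strongly log-concave. They are closed under products, nonnegative rescaling of variables, and polarisation. If the degree in $w_0$ is at most $m$, polarisation replaces $w_0^k$ by $e_k(y_1,\dots,y_m)/\binom mk$, where $e_k$ is the elementary symmetric polynomial.

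**(B) Cryan–Guo–Mousa** [7, Corollary 2]. Let $\pi$ be a distribution on $r$-element sets with strongly log-concave generating polynomial. Let $P$ be the chain that deletes a uniform element and then adds an element with probability proportional to the $\pi$-weight of the resulting set. Then
$$\pi(|f-\pi(f)|\ge t)\le2\exp\Big(-\frac{t^2}{2rV_f}\Big),\qquad V_f=\max_X\sum_YP(X,Y)(f(X)-f(Y))^2.$$

For the next result, a *height function* on a subset of $\mathbb Z^2$ is an integer-valued function that is even at even sites, odd at odd sites, and differs by $1$ across nearest-neighbour edges. A *tile* is a unit square of $\mathbb Z^2$. The six-vertex weight $W_t(h)$ of a tile $t$ is $c$ if $h$ is constant on each of its two diagonals, and $1$ otherwise. The weight of $h$ is the product of its tile weights.

**(C) Duminil-Copin–Karrila–Manolescu–Oulamara** [9, a special case of Theorem 1.4]. For $c\in[1,2]$ there are $c_0>0$ and $n_0\ge1$ with the following property. Let $n\ge n_0$, and consider the six-vertex measure on $[-8n,8n]^2$ with any admissible boundary values of modulus at most $1$. With probability at least $c_0$, there is a nearest-neighbour circuit in $[-8n,8n]^2\setminus[-n,n]^2$ that surrounds $[-n,n]^2$ and on which $h\ge2$.

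We also use the mass transport principle on $\mathbb Z^d$, Holley's inequality, Griffiths' second inequality, and the Burton–Keane theorem [5]. The last says that a translation-invariant finite-energy percolation on $\mathbb Z^d$ has at most one infinite cluster almost surely.

## 3. Two substitutes for FKG

### 3.1 Half-space clusters

In Sections 3 and 4, the *level* of a point is its last coordinate, and the level of an edge is that of its midpoint. For $w\ge1$, consider the cluster of $0$ formed by the open edges with level in $[0,w)$. Let $E_w$ be the event that this cluster reaches level $w$ and that $0$ is the lexicographically least of its vertices at level $0$.

**Lemma 3** (after Timár [17]). If $\mu$ is translation invariant and has finite energy, then $\mu(E_w)\to0$ as $w\to\infty$.

*Proof.* The events $E_w$ decrease. Let $\mathcal C$ be the cluster of $0$ in the half-space of nonnegative levels, and call its set of level-$0$ vertices its *trace*. On $\bigcap_wE_w$, the cluster $\mathcal C$ is infinite and $0$ is the least element of its trace. Suppose this has positive probability.

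Let each level-$0$ vertex send unit mass to the least element of the trace of its half-space cluster, if there is one. By mass transport in $\mathbb Z^{d-1}$, a trace with a least element is almost surely finite. So there is a deterministic finite set $T$ such that, with positive probability, $\mathcal C$ is infinite and has trace $T$.

This event depends only on edges in the half-space. By finite energy, with positive probability it occurs and all edges going down from $T$ are closed. Then $\mathcal C$ is an infinite cluster of $\mathbb Z^d$ with a finite nonempty set of lowest vertices. Let every vertex of every such cluster send unit mass to the least of the cluster's lowest vertices. Each vertex sends at most one unit, but the expected mass received is infinite. This contradicts the mass transport principle. ∎

### 3.2 Concentration

For a function $f$ of finitely many edges, let $\delta_e(f)$ be the largest change in $f$ caused by flipping $e$. Put $\|f\|^2=\sum_e\delta_e(f)^2$.

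**Lemma 4.** There is $K=K(p,q)$ such that, for all $F$, $\xi$ and $f$,
$$\log\phi_F^\xi(e^f)\le\phi_F^\xi(f)+K\|f\|^2.\tag{2}$$

*Proof.* Let $n=|F|$, and use the graphic matroid of the graph in which the blocks of $\xi$ are identified. Then $\phi_F^\xi(A)$ is proportional to $u(A)=v^{|A|}q^{-\operatorname{rk}A}$.

In the polynomial in (A), rescale each $w_e$ by $v$, multiply by $w_0^n$, and polarise $w_0$ into $2n$ variables indexed by a set $Y$. This shows that
$$\pi(A\cup B)\propto u(A)\Big/\binom{2n}{|B|},\qquad A\subset F,\quad B\subset Y,\quad |A|+|B|=2n,$$
is strongly log-concave. Its $A$-marginal is $\phi_F^\xi$.

In one step of the chain in (B), a given edge is deleted with probability at most $1/(2n)$. Let $A'\cup B'$ be the set after the deletion. Adding a given edge has weight at most $(v/q)\,u(A')/\binom{2n}{|B'|}$. The total weight of adding an element of $Y$ is
$$\frac{(2n-|B'|)\,u(A')}{\binom{2n}{|B'|+1}}=\frac{(|B'|+1)\,u(A')}{\binom{2n}{|B'|}},$$
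and $|B'|+1=2n-|A'|\ge n$. So a given edge is added with probability at most $v/(qn)$. Therefore
$$V_f\le2\Big(\frac1{2n}+\frac v{qn}\Big)\|f\|^2.$$
By (B) with $r=2n$,
$$\phi_F^\xi\big(|f-\phi_F^\xi(f)|\ge t\big)\le2\exp\Big(-\frac{t^2}{(4+8v/q)\|f\|^2}\Big).$$
For a centred variable, this sub-Gaussian tail bound implies (2), with $K$ a universal multiple of $4+8v/q$. ∎

Suppose $\xi'$ arises from $\xi$ by $j$ mergers of two blocks. Then $0\le k^\xi-k^{\xi'}\le j$, so
$$e^{-bj}\phi_F^\xi\le\phi_F^{\xi'}\le e^{bj}\phi_F^\xi.\tag{3}$$

If a probability measure $\nu$ satisfies $\nu\le e^A\phi_F^0$, then Jensen's inequality and (2) give $\lambda(\nu(f)-\phi_F^0(f))\le A+K\lambda^2\|f\|^2$ for all real $\lambda$. Optimising over $\lambda$,
$$|\nu(f)-\phi_F^0(f)|\le2\sqrt{KA}\,\|f\|.\tag{4}$$
By (3), this applies with $A=b|\partial F|$ to the marginal of any element of $\mathcal G$. Hence, for $\mu,\mu'\in\mathcal G$ and $f$ depending only on $F$,
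$$|\mu(f)-\mu'(f)|\le4\sqrt{Kb|\partial F|}\,\|f\|.\tag{5}$$

## 4. Proof of Theorem 1

By averaging and compactness, choose $\phi\in\mathcal G$ invariant under translations and under reflection of the last coordinate. Put $a_w=\phi(E_w)$, so that $a_w\to0$ by Lemma 3.

Let $g$ depend only on edges inside $[-r,r]^d$. Fix $\lambda>0$ and integers $w>r$ and $J\ge1$, and put $n=L^{d-1}$. Constants $C$ depend only on $d,p,q,g$. Terms $o(n)$ refer to $L\to\infty$ with $\lambda,w,J$ fixed, and are uniform in $\mu$.

Given $\mu\in\mathcal G$, choose signs $s_z$ so that $S=\sum_{z\in Z_L}s_zg_z$ satisfies
$$\mu(S)-\phi(S)=\sum_{z\in Z_L}|\mu(g_z)-\phi(g)|.$$
Note that $\|S\|^2\le Cn$.

**Step 1: layers.** Consider the prism $[-r,L+r]^{d-1}\times\mathbb Z$. A *side vertex* is a vertex of the prism with a neighbour outside it. Let $R_j$ be the set of edges of the prism with level in $(-jw,jw)$, and let $A_j=R_{j+1}\setminus R_j$ for $1\le j\le J$.

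The function $S$ depends only on $R_1$. The layers $A_j$ are disjoint, and $|A_j|\le Cwn$. There are $o(n)$ side vertices in $V(R_{J+1})$, and $|\partial R_{J+1}|=2n+o(n)$.

Let $X_j$ count the clusters of $\omega\cap A_j$ that join level $jw$ to level $(j+1)w$, or level $-jw$ to level $-(j+1)w$. Such a cluster, if it has no side vertex, is a whole cluster of the corresponding infinite slab. Its least vertex at level $\pm jw$ then witnesses a translate of $E_w$ or of its reflection. Hence
$$\phi(X_j)\le2a_wn+o(n).\tag{6}$$

**Step 2: one layer nearly determines the boundary condition.** Sample the marginal of $\mu$ on $R_{J+1}$ by first choosing a random $\xi$ and then sampling $\omega$ from $\phi^\xi_{R_{J+1}}$. Let $\xi_j$ be the partition of $\partial R_j$ induced by $\xi$ and the open edges of $R_{J+1}\setminus R_j$. Given these data, the configuration in $R_j$ has law $\phi_{R_j}^{\xi_j}$.

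Let $\eta_j$ be the partition of $\partial R_j$ induced by the open edges of $A_j$ alone. It refines $\xi_j$. A block of $\eta_j$ can be enlarged in $\xi_j$ only if its cluster contains a side vertex or reaches level $\pm(j+1)w$. So $\xi_j$ arises from $\eta_j$ by at most $X_j+o(n)$ mergers.

For a partition $\eta$ of $\partial R_j$, set $\Psi_j(\eta)=\log\phi_{R_j}^\eta(e^{\lambda S})$. By Jensen's inequality and (2),
$$0\le\Psi_j(\eta)-\lambda\phi_{R_j}^\eta(S)\le C\lambda^2n.$$
By (3), one merger changes $\Psi_j$ by at most $b$. Taking $\eta=\xi_j$ and averaging gives
$$\big|\lambda\mu(S)-\mu(\Psi_j(\eta_j))\big|\le C\lambda^2n+b\,\mu(X_j)+o(n).\tag{7}$$
The same bound holds with $\phi$ in place of $\mu$, for the same $S$.

**Step 3: averaging over layers.** Put
$$\bar\Psi=\frac1J\sum_{j=1}^J\Psi_j(\eta_j),\qquad\bar X=\frac1J\sum_{j=1}^JX_j.$$
Flipping an edge of $A_j$ changes $X_j$ by at most $1$ and $\eta_j$ by at most one merger or split. It does not affect the other layers. Thus $\|\bar\Psi\|^2+\|\bar X\|^2\le Cwn/J$. By (5) on $R_{J+1}$,
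$$|\mu(\bar\Psi)-\phi(\bar\Psi)|+|\mu(\bar X)-\phi(\bar X)|\le Cn\sqrt{w/J}+o(n).$$
Combining this with (6) and (7), we obtain
$$\lambda\big(\mu(S)-\phi(S)\big)\le Cn\big(\lambda^2+a_w+\sqrt{w/J}\big)+o(n).$$
Divide by $\lambda n$ and take the supremum over $\mu$. Let $L\to\infty$, then $J\to\infty$, then $w\to\infty$, and finally $\lambda\to0$. This proves (1).

If $\mu$ is invariant under a finite-index subgroup of $\mathbb Z^{d-1}\times\{0\}$, then $\mu(g_z)=\mu(g)$ for a positive proportion of $z\in Z_L$. So (1) gives $\mu=\phi$.

Images of $\phi$ under lattice symmetries are translation-invariant elements of $\mathcal G_{p,q}$. So are limit points of torus measures, and limit points of $\phi_{p',q}$ as $p'\to p$. All of them therefore equal $\phi$. ∎

We will need the following way to recognise $\phi$.

**Lemma 5.** Suppose $|\partial F_N|=o(|F_N|)$, and let $\nu_N\le e^{o(|F_N|)}\phi_{F_N}^0$ be probability measures. Let $g$ be local. Let $I_N$ be a set of translations $z$ for which $g_z$ depends only on $F_N$, with $\liminf|I_N|/|F_N|>0$. Then
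$$\frac1{|I_N|}\sum_{z\in I_N}\nu_N(g_z)\longrightarrow\phi(g).$$

*Proof.* The function $f=|I_N|^{-1}\sum_{z\in I_N}g_z$ satisfies $\phi(f)=\phi(g)$ and $\|f\|^2=O(1/|F_N|)$. Apply (4) to $\nu_N$ and to the marginal of $\phi$. ∎

## 5. Comparison with the six-vertex model

From now on $d=2$ and $p=p_{\rm sd}$, so $v=\sqrt q$. Define $\sigma\in(\pi/3,\pi/2)$ by $2\cos\sigma=\sqrt q$, and put
$$c=2\cos(\sigma/2)\in(\sqrt2,\sqrt3),\qquad\alpha=\frac\pi2-\sigma,\qquad\kappa=\cos2\alpha=1-\frac q2\in\Big(\frac12,1\Big).$$

### 5.1 Curves and heights

We redraw the primal lattice as the even sites of $\mathbb Z^2$, joined along diagonals of tiles. The odd sites form the dual lattice. Primal graph distance becomes $\|\cdot\|_\infty$.

Let $\Delta=[-N,N]^2$, and let $F_N$ be the set of even diagonals of its tiles. A configuration $\omega\subset F_N$ declares each tile open or closed. Draw the even diagonal in each open tile and the odd diagonal in each closed tile. In each tile, also draw the two quarter-circles of radius $1/2$ centred at the corners not on the drawn diagonal.

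The quarter-circles join into disjoint simple *curves*. These are closed *loops*, together with $4N$ *arcs* whose ends lie on the boundary of $\Delta$. Each nearest-neighbour edge in $\Delta$ meets exactly one curve, at its midpoint.

The components of the complement of the curves in $\Delta$ are called *regions*. The sites of a region form one connected component of the graph of drawn diagonals. Each curve cuts $\Delta$ in two. So the regions are the vertices of a tree whose edges are the curves, and each curve joins an even region to an odd region.

A height function is *compatible* with $\omega$ if it is constant on every drawn diagonal. Fix distinct even sites $x,y\in\Delta$. Compatible height functions with $h(y)=0$ correspond bijectively to orientations of the curves, by putting the higher side on the left:
$$h(z)=\sum_\ell\big(\mathbf 1\{z\text{ is left of }\ell\}-\mathbf 1\{y\text{ is left of }\ell\}\big).\tag{8}$$

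Let $\tau_\ell$ be the total turning of an oriented curve $\ell$. For a loop, $\tau_\ell=\pm2\pi$. An arc meets the boundary perpendicularly. Closing it up along the boundary on its left gives $\tau_\ell+\pi+j\pi/2=2\pi$, where $j\in\{0,\dots,4\}$ is the number of corners passed. Thus $|\tau_\ell|\le\pi$ for arcs.

Define a probability measure on configurations by
$$\nu_N(\omega)\propto\prod_\ell2\cos\Big(\frac{\sigma\tau_\ell}{2\pi}\Big).$$
It does not depend on the orientations, or on $x$ and $y$.

**Lemma 6.** We have $\nu_N\le e^{CN}\phi_{F_N}^0$, with $C=C(q)$.

*Proof.* Each loop has weight $\sqrt q$, and each of the $4N$ arcs has weight in $[c,2]$.

Declare all tiles outside $\Delta$ closed. By Euler's formula, the number of curves bounding the open clusters of $(V(F_N),\omega)$ is $2k^0(\omega)+|\omega|-|V(F_N)|$. These curves are the loops, together with at most $4N$ others, each of which contains an arc.

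So, up to a constant and a factor $e^{O(N)}$, the weight of $\omega$ is $\sqrt q^{\,|\omega|+2k^0(\omega)}=v^{|\omega|}q^{k^0(\omega)}$. ∎

### 5.2 A one-sided bound

Let $\mathbb P$ be the law on height functions on $\Delta$ with $h(y)=0$ and weight $W(h)=\prod_tW_t(h)$. No boundary values are imposed. Write $\mathbb E$ for its expectation.

**Proposition 7.** We have $\nu_N(x\leftrightarrow y)\le\mathbb E\,e^{i\alpha h(x)}$.

*Proof.* Give a compatible pair $(\omega,h)$ the weight $\prod_\ell e^{i\sigma\tau_\ell/2\pi}$, with the curves oriented by $h$. This weight factorises over quarter-circles. A quarter-circle contributes $e^{i\sigma/4}$ if its centre is higher than the drawn diagonal, and $e^{-i\sigma/4}$ otherwise.

Fix $h$ and sum over the compatible states of one tile. If $h$ is constant on only one diagonal, there is one state, of weight $1$. If it is constant on both, there are two states, of total weight $e^{i\sigma/2}+e^{-i\sigma/2}=c$. So summing over $\omega$ gives $W(h)$.

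Now insert the factor $e^{ish(x)}$ and sum over orientations first. By (8),
$$\sum_hW(h)e^{ish(x)}=\sum_\omega\prod_\ell2\cos\Big(\frac{\sigma\tau_\ell}{2\pi}+s\,\varepsilon_\ell\Big).\tag{9}$$
Here each curve has an arbitrary reference orientation, and $\varepsilon_\ell\in\{0,\pm1\}$ is its summand in (8) for $z=x$.

At $s=0$, identity (9) says that $\mathbb P$ and $\nu_N$ have the same normalising constant. At $s=\alpha$, every angle has modulus at most $\sigma+\alpha=\pi/2$, so every term on the right is nonnegative. If $x\leftrightarrow y$, no curve separates $x$ from $y$. Then all $\varepsilon_\ell$ vanish, and the term equals the $\nu_N$-weight of $\omega$. Discarding the other terms proves the claim. ∎

## 6. Decay of the characteristic function

Write $Q_n=x+[-n,n]^2$.

**Proposition 8.** There is $\gamma=\gamma(q)>0$ such that, whenever $Q_{\|x-y\|_\infty}\subset\Delta$,
$$\mathbb E\,e^{i\alpha h(x)}\le2(1+\|x-y\|_\infty)^{-\gamma}.$$

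We will write $h(x)$ as a sum of $M$ independent steps $\pm2$, and then show that $M$ is at least of logarithmic order.

### 6.1 A circuit estimate

Let $B$ be a finite set of sites, and let $T$ be a set of tiles whose corners lie in $B$. Let $D\subset B$ be a set of even sites meeting every nearest-neighbour component of $B$. Let $\mathbb P_{B,T,D}$ be the law on height functions on $B$ that vanish on $D$, with weight $W_T(h)=\prod_{t\in T}W_t(h)$.

**Lemma 9.** There are $C,\beta>0$, depending only on $c$, with the following property. Suppose the sites of $Q_n$ lie in $B\setminus D$ and its tiles lie in $T$. For $0\le m\le n$, with $\mathbb P_{B,T,D}$-probability at least
$$1-C\Big(\frac{m+1}{n+1}\Big)^\beta,$$
there is a nearest-neighbour circuit in $Q_n\setminus Q_m$ that surrounds $Q_m$ and on which $|h|\ge2$.

*Proof.* We first check that the law of $H=|h|$ satisfies the FKG lattice condition. Positive association of $|h|$ is known from [9]; we include the argument to cover our domains.

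The possible values of $H$ are the nonnegative height functions vanishing on $D$. They form a finite distributive lattice. If $t$ has even corners $u,u'$ and odd corners $o_t,o_t'$, then
$$W_t(H)=c^{\,1-|H(u)-H(u')|/2-|H(o_t)-H(o_t')|/2}.$$
Since $c\ge1$ and $(a,a')\mapsto|a-a'|$ is submodular, $W_T$ satisfies the lattice condition.

Let $A(H)$ be the set of even sites where $H>0$. Recovering $h$ from $H$ amounts to choosing signs $s$ on the odd sites that are constant on the neighbours in $B$ of each $u\in A(H)$. If $s(o_t)=s(o_t')$, then $W_t(h)=W_t(H)$. Otherwise both even corners have height $0$, and $W_t(h)=W_t(H)/c$. Hence
$$\mathbb P_{B,T,D}(|h|=H)\propto W_T(H)\,I(\mathcal E_{A(H)}).$$
Here $I$ is the ferromagnetic Ising measure with weight $\prod_{t\in T}c^{-\mathbf 1\{s(o_t)\ne s(o_t')\}}$, and $\mathcal E_A$ is the event that $s$ is constant on the neighbours of each $u\in A$.

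The indicator of $\mathcal E_A$ is a product of factors $(1+s(o)s(o'))/2$. Conditioning $I$ on $\mathcal E_{A\cap A'}$ gives a ferromagnet on a contracted graph. Griffiths' second inequality for that ferromagnet yields
$$I(\mathcal E_{A\cup A'})\,I(\mathcal E_{A\cap A'})\ge I(\mathcal E_A)\,I(\mathcal E_{A'}).$$
The map $H\mapsto A(H)$ sends maxima to unions and minima to intersections. The lattice condition follows.

Now let $k\ge n_0$ with $8k\le n$. Let $O_k$ be the event that $H\ge2$ on a circuit in $Q_{8k}\setminus Q_k$ surrounding $Q_k$. Condition on $H$ outside $Q_{8k-1}$. By Holley's inequality, the conditional probability of $O_k$ is smallest when those values are minimal, namely $0$ at even sites and $1$ at odd sites. In that case, condition also on their signs. The law in $Q_{8k}$ is then a six-vertex measure with boundary values of modulus at most $1$. By (C),
$$\mathbb P_{B,T,D}\big(O_k\ \big|\ H\text{ outside }Q_{8k-1}\big)\ge c_0.$$

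Apply this bound successively, from the outside in, to the scales $k=8^i\max(m,n_0)$ with $8k\le n$. If there are $j$ such scales, all the events $O_k$ fail with probability at most $(1-c_0)^j$. This gives the stated bound. ∎

### 6.2 Proof of Proposition 8

**A positive coupling.** We use the percolation representation of the six-vertex model from [16, 11]. Consider compatible pairs $(\zeta,h)$ on $\Delta$ with $h(y)=0$, where $\zeta$ is a tile configuration. Give a tile weight $c-1$ if it is closed and its even corners have equal heights, and weight $1$ otherwise. Summing over $\zeta$ gives $W(h)$, so this extends $\mathbb P$ to a probability measure on pairs. Curves and regions now refer to $\zeta$.

Follow the path in the tree of regions from the region of $y$ to the region of $x$. Successive even regions on this path differ in height by $0$ or $\pm2$. Let $\ell_1,\dots,\ell_M$ be, in order, the curves through which the path enters an even region whose height differs from that of the preceding even region. Let $k_j$ be the height of the region entered through $\ell_j$, and put $k_0=0$. Then
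$$k_j-k_{j-1}=\pm2,\qquad h(x)=k_M.$$

For $1\le j\le M$, define:

- $B_j$, the sites on the $x$-side of $\ell_j$;
- $T_j$, the tiles on that side which $\ell_j$ does not visit;
- $D_j$, the even endpoints of the nearest-neighbour edges met by $\ell_j$.

Then $h=k_j$ on $D_j$, and every edge of $\Delta$ leaving $B_j$ does so from $D_j$. For $j=0$, let $B_0$ and $T_0$ consist of all sites and tiles of $\Delta$, and let $D_0=\{y\}$.

**Markov property and reflection.** Consider a tile visited by $\ell_j$. If it is open, its weight is $1$ and its drawn diagonal joins two sites of $D_j$. If it is closed, all its corners in $B_j$ belong to $D_j$. In both cases, neither its weight nor its compatibility constraint involves the heights on $B_j\setminus D_j$.

Moreover, changing the states of $T_j$ and the heights on $B_j\setminus D_j$ does not change $\ell_1,\dots,\ell_j$. It follows that

$$\text{given } \{M\ge j\} \text{ and } \ell_j,\text{ the restriction of } h-k_j \text{ to } B_j \text{ has law } \mathbb P_{B_j,T_j,D_j}.\tag{10}$$

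For $j=0$ there is no conditioning.

For the same reasons, replacing $h$ by $2k_j-h$ on $B_j$, with $\zeta$ fixed, is a weight-preserving involution of $\{M\ge j\}$. It keeps $M$ and all the curves $\ell_i$, and it negates exactly the increments $k_i-k_{i-1}$ with $i>j$. These operations generate all sign changes. So, given $M$, the increments are independent and uniform on $\{\pm2\}$. Therefore
$$\mathbb E\,e^{i\alpha h(x)}=\mathbb E\,\kappa^M.\tag{11}$$

**Successive curves rarely skip many scales.** For $1\le j\le M$, let $\rho_j$ be $1$ plus the $\ell^\infty$-distance from $x$ to the set of corners of tiles visited by $\ell_j$. Put $\rho_0=1+\|x-y\|_\infty$ and $\rho_{M+1}=1$. Since $\ell_j$ separates $x$ from $y$, we have $\rho_j\le\rho_0$.

Let $j\le M$, and suppose $n=\rho_j-2\ge0$. Then $Q_n\subset\Delta$, its sites lie in $B_j\setminus D_j$, and its tiles lie in $T_j$. Suppose that a circuit $\Gamma\subset Q_n\setminus Q_m$ surrounds $Q_m$ and that $|h-k_j|\ge2$ on $\Gamma$. We claim that $j<M$ and $\rho_{j+1}\ge m+2$.

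Let $U$ be the set of sites in the regions of the tree path between $\ell_j$ and $\ell_{j+1}$. Start at the region of $y$ if $j=0$, and end at the region of $x$ if $j=M$. On $U$ we have $|h-k_j|\le1$, so $U$ misses $\Gamma$. The set $U$ contains $D_j$, which lies outside $\Gamma$. It is connected by nearest-neighbour and diagonal steps, and such steps cannot cross $\Gamma$ without meeting one of its sites. So $U$ lies outside $\Gamma$.

In particular $x\notin U$, so $j<M$. Every tile visited by $\ell_{j+1}$ has a corner in $U$, and hence has no corner strictly inside $\Gamma$. This proves the claim.

For $2\le t\le\rho_j$, apply (10) and Lemma 9 with $m+1=\lfloor\rho_j/t\rfloor$. On $\{M\ge j\}$ this gives
$$\mathbb P(\rho_j/\rho_{j+1}\ge t\mid\ell_j)\le C't^{-\beta},$$
with $C'=C'(c)$. After enlarging $C'$, the bound holds for all $t\ge1$, since the probability is zero for $t>\rho_j$. Choose $\gamma\in(0,\beta)$ so small that $1+C'\gamma/(\beta-\gamma)\le1/\kappa$. Integrating the tail bound gives
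$$\mathbb E\big[(\rho_j/\rho_{j+1})^\gamma\mid\ell_j\big]\le1/\kappa\qquad\text{on }\{M\ge j\}.\tag{12}$$

Put $Y_j=\kappa^i\rho_i^{-\gamma}$, where $i=\min(j,M+1)$. By (12), $\mathbb EY_{j+1}\le\mathbb EY_j$. Since $M$ is bounded,
$$\mathbb E\,\kappa^{M+1}\le Y_0=\rho_0^{-\gamma}.$$
Together with (11) and $\kappa>1/2$, this proves Proposition 8. ∎

## 7. Proof of Theorem 2

**Part 1.** Fix distinct primal vertices $x,y$ and a finite edge set $F$. Let $g$ be the indicator that $x$ and $y$ are joined by an open path in $F$. Let $I_N$ be the set of primal translations $z$ with $F+z\subset F_N$ and $Q_{\|x-y\|_\infty}+z\subset\Delta$. Propositions 7 and 8, applied to $x+z$ and $y+z$, give
$$\nu_N(g_z)\le2(1+\|x-y\|_\infty)^{-\gamma}\qquad(z\in I_N).$$
Both $|F_N|$ and $|I_N|$ are of order $N^2$, and $|\partial F_N|=O(N)$. By Lemmas 5 and 6, $\phi(g)$ satisfies the same bound. Let $F$ increase to the whole lattice. Returning to the original coordinates, which we use from now on, gives Part 1.

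**Part 2.** Let $\theta=\phi(0\leftrightarrow\infty)$ and $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$. By Burton–Keane there is at most one infinite cluster. By Cauchy–Schwarz and Part 1,
$$\theta^2|\Lambda_n|^2\le\phi\big(|\{x\in\Lambda_n:x\leftrightarrow\infty\}|^2\big)\le\sum_{x,y\in\Lambda_n}\phi(x\leftrightarrow y)=o(|\Lambda_n|^2).$$
So $\theta=0$.

At $p_{\rm sd}$, the dual of the free measure on a box is the wired measure on the dual box with the same parameters. This holds for every $q>0$ [12, §6.1]. By (3) and Lemma 5, the spatial averages of both the free and the wired measures converge to $\phi$. Hence $\phi$ is self-dual, and there is no infinite dual cluster either.

**Part 3.** By self-duality and invariance under quarter-turns, the rectangle $[0,n]\times[0,n-1]$ has an open left-to-right crossing with probability $1/2$. A union bound over the $n$ vertices of its left side gives $\phi(0\leftrightarrow\partial\Lambda_n)\ge1/(2n)$. The sets $\partial\Lambda_n$ are disjoint, so the mean cluster size is at least $\sum_n1/(2n)=\infty$.

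**Part 4.** By Theorem 1, probabilities of local events are continuous in $p$. Hence, for every $n$,
$$\limsup_{p\to p_{\rm sd}}\phi_{p,q}(0\leftrightarrow\infty)\le\phi(0\leftrightarrow\partial\Lambda_n).$$
The right side tends to $0$ by Part 2. Likewise, the lower limit of the mean cluster size is at least $\sum_{k\le n}\phi(0\leftrightarrow\partial\Lambda_k)$, which diverges by Part 3. ∎
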